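\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sD}{\mathsf D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Large values of cusp forms with arbitrary parameter]{Large values of cusp forms on $\GL_n$ with arbitrary spectral parameter}
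\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound from below the sup norm of every Hecke--Maass cusp form on $\GL_n$, assuming neither regularity nor temperedness. We prove that the resulting power of the eigenvalue is optimal for all large even $n$. For regular parameters we raise the exponent of Brumley and Templier, and we find a ray along which the values are larger still.
\end{abstract}

\maketitle

A cusp form of large Laplace eigenvalue $\lambda$ has a peak high in the cusp, just before it begins to decay. On the modular surface the peak has height about $\lambda^{1/12}$ \cite{Sa}. Brumley and Templier \cite{BT} discovered that on $\GL_n$ the height is at least $\lambda^{n(n-1)(n-2)/24-\eps}$, provided that the spectral parameter is tempered and stays in a cone away from the walls.

Two questions arise. How large must a cusp form be when nothing is assumed about its parameter? And how much do caustics add in the regular case? We answer the first exactly for large even $n$, and to within $1/8$ in the exponent for large odd $n$. The exponent is quadratic in $n$. For the second we obtain gains which are linear in $n$.

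\section{Statement of results}

Let $n\ge3$, let $S_n=\PGL_n(\R)/\mathrm{PO}(n)$, and fix a congruence subgroup $\Gamma$ of $\GL_n(\Z)$. Let $f$ be a Hecke--Maass cusp form on $\Gamma\backslash S_n$. We write its Langlands parameters as $2i\nu_1,\dots,2i\nu_n$, so that $\lambda\asymp1+|\nu|^2$, and $f$ is tempered at infinity when $\nu$ is real. We call $\nu$ \emph{regular} if it is real and $|\nu_j-\nu_l|\ge c|\nu|$ for $j\ne l$, with $c>0$ fixed. Implied constants may depend on $n,\Gamma,c,\eps$.

For regular $\nu$, Theorem 1.1 of \cite{BT} states that
\begin{equation}\label{BT}
\|f\|_\infty\gg\lambda^{c(n)/2-\eps}\|f\|_2,\qquad c(n)=\tfrac1{12}n(n-1)(n-2).
\end{equation}
According to \cite{FT} this has remained the best lower bound for general $n$. Upper bounds of the shape $\lambda^{n^3/16+O(n^2)}$ are due to Blomer, Harcos and Maga \cite{BHM}. Felber and T\'oth \cite{FT} showed that for the Whittaker function with regular parameter the exponent in \eqref{BT} is correct up to $O(n)$. The possibility of treating irregular $\nu$ is mentioned in \cite[\S5.3]{BT}, without a statement.

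\subsection{Arbitrary spectral parameters}
With $S$ running over subsets of $\{1,\dots,n\}$, put
\[
B_k(\nu)=\min_{|S|=k}\prod_{j\in S,\,l\notin S}(1+|\nu_j-\nu_l|),\qquad
\Delta(\nu)=\prod_{j<l}(1+|\nu_j-\nu_l|),
\]
\[
\cM(\nu)=\Big(\frac{B_1(\nu)\cdots B_{n-1}(\nu)}{\Delta(\nu)}\Big)^{1/2},\qquad
\gamma(n)=\frac14\Big\lfloor\frac{(n-2)^2}4\Big\rfloor+\frac1{12}.
\]

\begin{thm}\label{main}
Every Hecke--Maass cusp form on $\Gamma\backslash S_n$ satisfies
\[
\|f\|_\infty\gg\lambda^{-\eps}\max\big(\cM(\nu),\lambda^{\gamma(n)}\big)\|f\|_2.
\]
\end{thm}

For regular $\nu$ we have $\cM(\nu)\asymp\lambda^{c(n)/2}$, so this contains \eqref{BT}. The next result is a converse.

\begin{thm}\label{sharp}
There is an absolute constant $n_0$ with the following property. For $n\ge n_0$ and every large $T$ there is a Hecke--Maass cusp form for $\GL_n(\Z)$ with $\lambda\asymp T^2$ and
\[
\|f\|_\infty\ll\lambda^{\gamma(n)+\eps}\|f\|_2\quad(n\text{ even}),\qquad
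\|f\|_\infty\ll\lambda^{\gamma(n)+1/8+\eps}\|f\|_2\quad(n\text{ odd}).
\]
\end{thm}

\begin{cor}
For even $n\ge n_0$, as $f$ runs over the Hecke--Maass cusp forms on $\Gamma\backslash S_n$,
\[
\liminf_{\lambda\to\infty}\frac{\log(\|f\|_\infty/\|f\|_2)}{\log\lambda}=\frac{(n-2)^2}{16}+\frac1{12}.
\]
\end{cor}

In particular, for large $n$ the bound \eqref{BT} is false without a hypothesis on $\nu$.

\subsection{Regular spectral parameters}
Put $\phi_j=\pi(j-\frac12)/n$ and $\xi^0=(2\cos\phi_1,\dots,2\cos\phi_n)$. Up to the factor $2$, these are the zeros of the $n$th Chebyshev polynomial.

\begin{thm}\label{reg}
\begin{enumerate}
\item[(a)] If $\nu$ is regular, then $\|f\|_\infty\gg\lambda^{\frac{c(n)}2+\frac1{12}\lfloor\frac n2\rfloor-\eps}\|f\|_2$.
\item[(b)] If $|\nu-T\xi^0|\le T^{1/4}$ with $T$ large, then $\|f\|_\infty\gg\lambda^{\frac{c(n)}2+\frac18\lfloor\frac{n-1}2\rfloor-\eps}\|f\|_2$. Such forms exist for every large $T$.
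\end{enumerate}
\end{thm}

For $n=3$, part (b) gives the exponent $3/8$ which Brumley and Templier derived from the Pearcey function. It may be viewed as the extension of that result to every rank.

\begin{remark}
We have not computed $n_0$. We expect that the term $1/8$ in Theorem \ref{sharp} can be removed, but we do not prove this. Nor do we prove that either exponent in Theorem \ref{reg} is optimal.
\end{remark}

\section{Outline of proofs}

As in \cite{BT,Te}, the lower bounds come from the Whittaker function. We pair it with a wave packet whose Whittaker transform is a Gaussian. The known difference equations in the spectral variable locate the packet on the torus. Since the Gaussian is entire, walls and non-tempered parameters cause no difficulty. This gives $\cM(\nu)$, and Gaussians of suitable widths give Theorem \ref{reg}.

For given $\lambda$, the quantity $\cM(\nu)$ is smallest when all but one of the $\nu_j$ are close together. In that range steepest descent supplies a further factor $\lambda^{1/12}$.

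For Theorem \ref{sharp} we average $\|f\|_\infty^2$ over forms with such parameters. Their Fourier coefficients are concentrated near matrices of rank one, and we count the relevant lattice points throughout a Siegel set.

\section{Notation and preliminaries}

We write $\fa=\{x\in\R^n:\sum x_j=0\}$ and $\mathbf 1=(1,\dots,1)$, and $e_S$ for the indicator vector of $S$. The letters $c,C$ denote positive constants, and $w$ denotes a permutation.

\subsection{Whittaker functions}
For $x\in\R^n$ and $\nu=(\nu',\nu_n)\in\C^n$ we use Givental's normalization \cite{Gi,GLO}: $\psi_{\nu_1}(x_1)=e^{i\nu_1x_1}$ and
\begin{equation}\label{giv}
\psi_\nu(x)=\int_{\R^{n-1}}\psi_{\nu'}(z)\exp\Big(i\nu_n\big(\textstyle\sum x_j-\sum z_j\big)-\sum_{j<n}\big(e^{z_j-x_j}+e^{x_{j+1}-z_j}\big)\Big)dz.
\end{equation}
This is entire and symmetric in $\nu$. It satisfies $\overline{\psi_\nu}=\psi_{-\bar\nu}$, $\psi_{\nu+s\mathbf 1}(x)=e^{is\sum x_j}\psi_\nu(x)$ and $\psi_\nu(x+s\mathbf 1)=e^{is\sum\nu_j}\psi_\nu(x)$. Put
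\[
y_j=e^{(x_{j+1}-x_j)/2},\qquad \tau_k=e^{x_1+\dots+x_k-\frac kn\sum x_j},\qquad
\delta=\prod_{j<n}y_j^{j(n-j)}=\prod_{k<n}\tau_k^{-1}.
\]
For $x\in\fa$, $|\eta_j|\le\pi/4$ and bounded $\operatorname{Im}\nu$ we have
\begin{equation}\label{crude}
\psi_\nu(x+i\eta)\ll e^{C|\nu||\eta|+C|x|-\sum y_j},\qquad
\log\tau_k\ge c|x|-C\log\big(2+\textstyle\sum y_j\big).
\end{equation}
The first bound follows inductively by taking absolute values in \eqref{giv}. The second holds because $\log\tau_k$ is a combination of the $-\log y_j$ with strictly positive coefficients.

\subsection{Reduction to local estimates}
Put
\[
\cE(\nu)=\exp\Big(-\frac\pi2\sum_{j<l}|\operatorname{Re}(\nu_j-\nu_l)|\Big),\qquad
\cS(\nu)=\cE(\nu)^{-1}\sup_{\fa}\delta^{1/2}|\psi_\nu|.
\]
If $\nu$ comes from a cusp form, then $\bar\nu$ is a permutation of $\nu$, and $|\operatorname{Im}\nu_j|\le\frac14-\frac1{2(n^2+1)}$ by \cite{LRS}. The completed spherical Whittaker function $W_\nu$ is a constant multiple of $\delta^{1/2}\psi_\nu$, the simple roots being the $y_j/\pi$. Stade's formula \cite{St} gives
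\[
\|W_\nu\|_2^2\asymp\prod_{j,l}\Gamma\big(\tfrac12+i(\nu_j-\bar\nu_l)\big)\asymp\prod_{j<l}|\cosh\pi(\nu_j-\nu_l)|^{-1}\asymp\cE(\nu)^2.
\]
In \cite[\S4.1]{BT} it is shown that $\|f\|_\infty/\|f\|_2\gg\lambda^{-\eps}\|W_\nu\|_\infty/\|W_\nu\|_2$. That step uses multiplicity one, Rankin--Selberg unfolding and Li's bound \cite{Li}, and needs no hypothesis on $\nu$. Hence
\begin{equation}\label{red}
\|f\|_\infty\gg\lambda^{-\eps}\cS(\nu)\|f\|_2.
\end{equation}

\subsection{The Whittaker transform}
Let $\mathcal G$ be the space of symmetric entire functions on $\fa_\C=\C^n/\C\mathbf 1$ which are $O(e^{-c|\xi|^2})$ whenever $\operatorname{Im}\xi$ is bounded. For $h\in\mathcal G$ put
\[
h^\vee(x)=\int_\fa h(\xi)\psi_\xi(x)s(\xi)\,d\xi,\qquad
s(\xi)=c_n\prod_{j<l}(\xi_j-\xi_l)\sinh\pi(\xi_j-\xi_l)\ll\frac{\Delta(\xi)}{\cE(\xi)^2}.
\]
We quote two results. The first is the Plancherel theorem \cite[Ch.~15]{Wa}, \cite{Ko}. For the right $c_n$, the map $h\mapsto h^\vee$ extends to a unitary map from the symmetric part of $L^2(\fa,s)$ onto $L^2(\fa)$, whose inverse is integration against $\overline{\psi_\xi}$. The second is the system of dual Toda equations \cite{KL,Ba}, \cite[Theorem 3]{DE}:
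\begin{equation}\label{pieri}
\tau_k\psi_\xi=\sum_{|S|=k}\ \prod_{j\in S,\,l\notin S}\frac1{i(\xi_j-\xi_l)}\ \psi_{\xi-ie_S}\qquad\text{on }\fa.
\end{equation}
Define
\[
\sD_kh(\xi)=\sum_{|S|=k}\ \prod_{j\in S,\,l\notin S}\frac i{\xi_j-\xi_l}\ h(\xi+ie_S).
\]

\begin{lem}\label{transform}
Let $h\in\mathcal G$. Then $\sD_kh\in\mathcal G$ and $\tau_kh^\vee=(\sD_kh)^\vee$. For all $\xi,\nu\in\fa_\C$,
\begin{equation}\label{Dbound}
|\sD_kh(\xi)|\ll B_k(\xi)^{-1}\max_{|\zeta|\le C}|h(\xi+\zeta)|,\qquad
h(\bar\nu)=\int_\fa h^\vee\,\overline{\psi_\nu}\,dx.
\end{equation}
\end{lem}

\begin{proof}
The function $\sD_kh$ is symmetric, with at most simple poles along the walls, so it is entire. For some $r\le n^2$ all coordinate differences have modulus at least $1$ on the circle $\xi+z(1,2,\dots,n)$, $|z|=r$. The first bound is clear on that circle, and the maximum principle gives it at $\xi$.

Insert \eqref{pieri} in the definition of $h^\vee$. The zeros of $s$ cancel the poles, so we may shift $\xi$ by $ie_S$. Each factor $\sinh\pi(\xi_j-\xi_l)$ with $j\in S$, $l\notin S$ changes sign, and we obtain $(\sD_kh)^\vee$.

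It follows that $(1+\tau_1)^Nh^\vee\in L^2$ for all $N$. By \eqref{crude}, the integral in \eqref{Dbound} is then entire in $\bar\nu$, and it equals $h(\nu)$ for real $\nu$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{A weighted lower bound}

\begin{prop}\label{base}
Let $n\ge2$, fix $b_k>0$ and $A\ge0$, and let $\nu\in\fa_\C$ have bounded imaginary part. With $B_k=B_k(\nu)$,
\[
\sup_\fa|\psi_\nu|\prod_{k<n}(B_k\tau_k)^{-b_k}(1+B_k\tau_k)^{-A}\gg\cE(\nu)\Delta(\nu)^{-1/2}.
\]
In particular, taking $b_k=\frac12$ and $A=0$, we have $\cS(\nu)\gg\cM(\nu)$.
\end{prop}

\begin{proof}
Let $t=\operatorname{Re}\nu$ and $h(\xi)=\sum_we^{-\kappa(w\xi-t)\cdot(w\xi-t)}$, with $\kappa>0$ small and fixed. At $\xi=\bar\nu$ the term $w=1$ is at least $1$. The terms with $|wt-t|\le\kappa^{-3/4}$ have argument $O(\kappa^{1/4})$, and the others are $O(e^{-\kappa^{-1/2}})$. So $|h(\bar\nu)|\ge\frac12$.

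Let $M$ be the supremum, and fix an integer $N>A+\max b_k$. The measure $dx$ is a multiple of $\prod d\tau_k/\tau_k$. Hence Lemma \ref{transform} and Cauchy--Schwarz give
\[
1\ll M\int|h^\vee|\prod_k(B_k\tau_k)^{b_k}(1+B_k\tau_k)^A\,dx
\ll M\,\Big\|\prod_k(1+B_k\sD_k)^Nh\Big\|_{L^2(\fa,s)}.
\]
The logarithms of $B_k,\Delta,\cE$ are symmetric Lipschitz functions. So \eqref{Dbound} shows that the function inside the norm is $\ll\sum_we^{-\kappa|w\xi-t|^2/2}$, and the norm is $\ll\Delta(\nu)^{1/2}/\cE(\nu)$.
\end{proof}

\subsection{The minimum of $\cM(\nu)$}

\begin{lem}\label{comb}
Let $\operatorname{Im}\nu$ be bounded. Let $T-1$ be the diameter of the $\operatorname{Re}\nu_j$, and $Q-1$ the least diameter of $n-1$ of them. Then $\cM(\nu)^2\gg T^{e_n}Q$, where $e_n=\lfloor(n-2)^2/4\rfloor$.
\end{lem}

\begin{proof}
For $r\ge1$, colour the indices by cutting the set of $\operatorname{Re}\nu_j$ at every gap longer than $r$. Up to $O(1)$, $\log(1+|\nu_j-\nu_l|)$ is the $dr/r$-measure of the set of $r$ for which $j,l$ have different colours. Thus $\log\cM^2\ge\int_1^\infty e(r)\,dr/r-O(1)$, where
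\[
e=\sum_k\min_{|S|=k}\operatorname{cut}(S)-\#\{\text{bicoloured pairs}\}
\]
and $\operatorname{cut}(S)$ counts the bicoloured pairs separated by $S$.

If $S$ has $k_i$ elements in the $i$th class, of size $n_i$, then $\operatorname{cut}(S)=k(n-k)-\sum k_i(n_i-k_i)$. By concavity, minimizing sets can be built greedily, one element at a time. Renumber so that they are the sets $\{1,\dots,k\}$. Then $e=\sum(l-j-1)$, summed over bicoloured pairs $j<l$.

We claim that $e\ge e_n$ for any non-constant colouring, with strict inequality unless a class has $n-1$ elements. This is clear for $n\le3$, so let $n\ge4$. If $1$ and $n$ have different colours, every other index differs from one of them, and
\[
e\ge n-2+\sum_{j=2}^{n-1}\min(j-2,n-1-j)=n-2+e_{n-1}>e_n.
\]
Otherwise each of the $s\ge1$ indices of another colour contributes $n-3$ through its pairs with $1$ and $n$. If $\{2,\dots,n-1\}$ has one colour, then $e=(n-2)(n-3)>e_n$. If not, induction gives $e\ge s(n-3)+e_{n-2}=e_n+(s-1)(n-3)$. This proves the claim.

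The colouring is non-constant for $r<(T-1)/n$, and all its classes have fewer than $n-1$ elements for $r<(Q-1)/n$. The lemma follows.
\end{proof}

\subsection{One isolated parameter}
Note that $2\gamma(n)=e_n/2+1/6$. If $Q\gg T^{1/3}$, Theorem \ref{main} therefore follows from \eqref{red}, Proposition \ref{base} and Lemma \ref{comb}. Otherwise one $\nu_j$ is far from the rest, and it is real because $\bar\nu$ is a permutation of $\nu$. The function $\cS$ is invariant under real translations and under $\nu\mapsto-\bar\nu$. So it remains to prove the following.

\begin{prop}
There is $\eps_0>0$ such that $\cS(\nu)\gg T^{2\gamma(n)}$ whenever $\nu=(\nu',T)$, with $T$ large, $\sum\nu_j'=0$, $\operatorname{Im}\nu'$ bounded and $Q:=1+|\nu'|\le\eps_0T^{1/3}$.
\end{prop}

\begin{proof}
Primes refer to $\GL_{n-1}$. Note that $\psi_{\nu'}$ is invariant under translation by $\C\mathbf 1$. Let $k=\lfloor n/2\rfloor$.

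\smallskip\noindent\textsc{Choice of $z^*$.} Define $b_j$ by
\[
\prod_{j}\tau_j'^{\,-2b_j}=\prod_{j<k}y_j'^{\,j(n-j)}\prod_{j\ge k}y_j'^{\,(j+1)(n-1-j)}.
\]
The numbers $-4b_j$ are the second differences of the sequence $j(n-j)$ with its $k$th term deleted, so $b_j\ge\frac12$. Let $F=\psi_{\nu'}\prod\tau_j'^{\,-b_j}(1+B_j'\tau_j')^{-A}$. For $A$ large and $\eta$ small, \eqref{crude} gives
\[
F(z+i\eta)\ll e^{CQ-|z|-\frac12\sum y_j'}\qquad(z\in\fa').
\]
So $|F|$ attains its maximum $M$ on $\fa'$ at a point $z^*$. Proposition \ref{base} and Lemma \ref{comb} give $M\gg\cE(\nu')\cM(\nu')\gg\cE(\nu')\ge e^{-CQ}$. Therefore $|z^*|\ll Q$ and $y_j'(z^*)\ll Q$.

The three lines theorem now gives $|F(z+i\eta)|\le Me^{CQ|\eta|}$. Together with Cauchy's estimate, this shows that for $\zeta$ with small imaginary part
\begin{equation}\label{bern}
\psi_{\nu'}(z^*+\zeta)=\psi_{\nu'}(z^*)\big(1+O(Q|\zeta|e^{CQ|\zeta|})\big).
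\end{equation}

\smallskip\noindent\textsc{Choice of $x$.} Define $x$ by
\[
e^{z_k^*-x_k}=e^{x_{k+1}-z_k^*}=T/2,\qquad e^{z_j^*-x_j}+e^{x_{j+1}-z_j^*}=T\quad(j\ne k).
\]
These equations can be solved successively outwards from $k$. The second summand is $O(Q^2/T)$ for $j<k$, and the first is $O(Q^2/T)$ for $j>k$. Hence $y_k=T/2$, while $y_j\asymp y_j'$ for $j<k$ and $y_j\asymp y_{j-1}'$ for $j>k$. Consequently
\begin{equation}\label{wt}
\delta(x)^{1/2}|\psi_{\nu'}(z^*)|\gg T^{k(n-k)/2}M.
\end{equation}

\smallskip\noindent\textsc{Steepest descent.} In \eqref{giv} write $z_j=\frac12(x_j+x_{j+1})-\frac{i\pi}2+u_j$. Up to a constant of modulus $e^{-(n-1)\pi T/2}$, the kernel is $\prod K_j(u_j)$, where $K_j(u)=\exp(-iTu+2iy_j\sinh u)$.

Let $g_j(s)=2y_jT^{-1}\cosh s-1$. Its zeros are $\pm s_j^*$, where $s_j^*=z_j^*-\frac12(x_j+x_{j+1})$. We have $s_k^*=0$, and $2\le|s_j^*|\ll Q+\log T$ for $j\ne k$. Move the contours to $u_j=s_j+i\eta_j$, where, for a small $c_1>0$,
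\[
\eta_k=c_1\min(|s_k|,1),\qquad \eta_j=c_1\min(g_j(s_j),1)\quad(j\ne k).
\]
To do this, first shift all variables together to $\eta_j=c_1$, and then deform on a compact set. On the new contours
\[
|K_j|=\exp\big(T(\eta_j-(1+g_j)\sin\eta_j)\big)\le\exp(-T|g_j\eta_j|/3).
\]

If some $s_j$ is at distance at least $1$ from both of $\pm s_j^*$, then $|K_j|\le e^{-cT}$. Suppose instead that every $s_j$ is within $1$ of $\pm s_j^*$, and that the sign is negative for some $j<k$. For the largest such $j$, both $|e^{x_{j+1}-z_j}|$ and $|e^{z_{j+1}-x_{j+1}}|$ are $\asymp T$. Then $|y_j'|\asymp T$, and \eqref{crude} supplies a factor $e^{-cT}$. The case $j>k$ is symmetric. The remaining factors integrate to $e^{O(Q+\log T)}$, so these ranges are negligible against $|\psi_{\nu'}(z^*)|\ge e^{-CQ}$.

In the range $|s_j-s_j^*|\le1$ we insert \eqref{bern}. The integral of $K_j$ has modulus $\asymp T^{-1/2}$ for $j\ne k$. That of $K_k=e^{iT(\sinh u-u)}$ has modulus $\asymp T^{-1/3}$, since $\mathrm{Ai}(0)\ne0$. As $|K_j|\le e^{-cT(s_j-s_j^*)^2}$ and $|K_k|\le e^{-cT|s_k|^3}$, the relative error is $O(QT^{-1/3})=O(\eps_0)$. Thus
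\[
|\psi_\nu(x)|\asymp e^{-(n-1)\pi T/2}\,T^{-(n-1)/2+1/6}\,|\psi_{\nu'}(z^*)|.
\]
Now use \eqref{wt}, together with $\cE(\nu)=e^{-(n-1)\pi T/2}\cE(\nu')$ and $k(n-k)-n+1=e_n$.
\end{proof}

\section{Proof of Theorem \ref{reg}}

We prove the lower bounds here. The existence statement is contained in Lemma \ref{exist}. In both cases $\nu$ is real and regular. We order it decreasingly, and in case (a) we put $T=|\nu|$.

\subsection{The symbols of the difference operators}
For $\xi,\theta\in\fa_\C$ let
\[
c_S(\xi)=\prod_{j\in S,\,l\notin S}\frac{\operatorname{sgn}(l-j)}{\xi_j-\xi_l},\qquad
\sigma_k(\xi,\theta)=\sum_{|S|=k}c_S(\xi)e^{\theta\cdot e_S},\qquad \sigma_k^\pm=\sigma_k\pm\sigma_{n-k}.
\]
Let $\iota(\xi)_j=-\xi_{n+1-j}$. Its eigenspaces $\fa^\pm$ in $\fa$ have dimensions $m_+=\lfloor n/2\rfloor$ and $m_-=\lfloor(n-1)/2\rfloor$. Passing to complements of subsets gives
\begin{equation}\label{sym}
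\sigma_{n-k}(\xi,\theta)=\sigma_k(\xi,-\theta)=\sigma_k(\iota\xi,\iota\theta).
\end{equation}

\begin{lem}\label{cheb}
Let $\theta_j^0=\log\cot(\phi_j/2)$. Then $\xi^0,\theta^0\in\fa^+$, and at $(\xi^0,\theta^0)$ the $\theta$-derivative of every $\sigma_k$ vanishes along $\fa^-$.
\end{lem}

\begin{proof}
The first claim follows from $\phi_{n+1-j}=\pi-\phi_j$. By Cauchy--Binet, $\sigma_k$ is the Gram determinant of $1,X,\dots,X^{k-1}$ for the measure with masses $e^{\theta_j}\prod_{l\ne j}|\xi_j-\xi_l|^{-1}$ at the points $\xi_j$. Since $\prod_l(2\cos\phi-\xi_l^0)=2\cos n\phi$, the masses at $(\xi^0,\theta^0)$ are $\frac2n\cos^2(\phi_j/2)$.

We have $\sum_j\cos r\phi_j=0$ for $0<r<2n$. So the orthonormal polynomials in $X=2\cos\phi$ are $\cos((l+\frac12)\phi)/\cos(\phi/2)$, for $0\le l<n$. Differentiating the Gram determinant in this basis gives
\[
\frac{\partial\log\sigma_k}{\partial\theta_j}=\frac2n\sum_{l=0}^{k-1}\cos^2\big((l+\tfrac12)\phi_j\big).
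\]
The values for $j$ and $n+1-j$ add up to $2k/n$. A vector in $\fa^-$ is symmetric under $j\mapsto n+1-j$ and has sum zero, so it is annihilated.
\end{proof}

With $\kappa>0$ small and fixed, choose parameters as follows.
\[
\begin{array}{c|ccccc}
 &\theta^*&R_+&R_-&\rho_+&\rho_-\\ \hline
\text{(a)}&0&T^{1/3}&T^{1/3}&T^{-2/3}&T^{-1/3}\\
\text{(b)}&\theta^0&\kappa T^{1/2}&T^{1/4}&T^{-1/2}&T^{-3/4}
\end{array}
\]
Consider the following $n-1$ real affine functions $L$ of $(X_1,\dots,X_{n-1})$:
\[
\frac{X_k+X_{n-k}-\sigma_k^+(\nu/T,\theta^*)}{\rho_+}\quad(k\le m_+),\qquad
\frac{X_k-X_{n-k}}{\rho_-}\quad(k\le m_-).
\]
Let $\ell(\xi,\theta)$ be the value of $L$ at $X_k=\sigma_k(\xi/T,\theta)$. In this section $\lesssim$ ignores powers of $\log T$. We claim that, for complex $\xi$ and $\theta$,
\begin{equation}\label{symb}
\ell(\xi,\theta)\lesssim1\qquad\text{if}\quad|(\xi-\nu)^\pm|\lesssim R_\pm,\quad|(\theta-\theta^*)^\pm|\le R_\pm^{-1}.
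\end{equation}
In case (a) this holds because, by \eqref{sym}, $\sigma_k^+$ is even and $\sigma_k^-$ is odd in $\theta$. In case (b), $\sigma_k^+$ is even and $\sigma_k^-$ is odd in $(\xi^-,\theta^-)$. By Lemma \ref{cheb}, $\sigma_k^-$ has no linear term in $\theta^-$ at $(\xi^0,\theta^0)$. Its lowest terms are therefore $\xi^-/T$, products of $\theta^-$ with an increment in $\fa^+$, and cubic terms in $\theta^-$. Each is $\lesssim T^{-3/4}$.

\subsection{The wave packet}
Let $q(\xi)=R_+^{-2}\,\xi^+\!\cdot\xi^++R_-^{-2}\,\xi^-\!\cdot\xi^-$, and put
\[
E(\xi)=e^{-\frac\pi2\sum_{j<l}(\xi_j-\xi_l)-i\theta^*\cdot(\xi-\nu)},\qquad h_1=Ee^{-q(\xi-\nu)},\qquad h=\sum_wh_1\circ w.
\]
For real $\xi$ in the chamber of $\nu$ we have $|E|=\cE$. Outside it $|\xi-\nu|\gg T$ and $|E|\le\cE e^{C|\xi-\nu|}$. So for small $\kappa$,
\begin{equation}\label{gauss}
h_1(\xi+\zeta)\ll\cE(\xi)e^{-q(\xi-\nu)/2}\qquad(\xi\in\fa,\ \zeta\ll1).
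\end{equation}
In particular $h(\nu)\sim\cE(\nu)$.

Let $P=\prod_L(1+iL)$, evaluated at the operators $X_k=T^{k(n-k)}\sD_k$. We claim that
\begin{equation}\label{Ph}
\int_\fa|Ph|^2s\,d\xi\lesssim T^{n(n-1)/2}R_+^{m_+}R_-^{m_-}.
\end{equation}
By \eqref{Dbound}, \eqref{gauss} and symmetry, we may restrict to $q(\xi-\nu)\le\log^2T$ and replace $h$ by $h_1$. There
\[
E^{-1}X_k(EG)=\sum_{|S|=k}c_S(\xi/T)e^{\theta^*\cdot e_S}G(\xi+ie_S).
\]
Suppose that $G$ is holomorphic and $\lesssim1$ on a complex neighbourhood of this region, of widths $\asymp R_\pm$. Taylor's formula, in coordinates adapted to $\fa^\pm$, gives
\[
E^{-1}L(EG)=\sum_{|\alpha|\le2}\frac1{\alpha!}\,\partial_\theta^\alpha\ell(\xi,\theta^*)\,(i\partial_\xi)^\alpha G+(\text{a remainder}\lesssim\rho_\pm^{-1}R_-^{-3}\le1).
\]
By \eqref{symb} and Cauchy's estimates, $\partial_\theta^\alpha\ell\lesssim R^\alpha$ and $\partial^\alpha_\xi G\lesssim R^{-\alpha}$. So $E^{-1}L(EG)\lesssim1$ on a neighbourhood of half the widths. Starting from $G=e^{-q(\xi-\nu)}$ and iterating proves \eqref{Ph}.

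Now regard $P$ as a function on $\fa$, through $X_k=T^{k(n-k)}\tau_k$. As $\delta^{-1}dx$ is a multiple of $\prod d\tau_k$,
\[
\int_\fa|P|^{-2}\delta^{-1}dx\ll T^{-(n^3-n)/6}\rho_+^{m_+}\rho_-^{m_-}.
\]
Lemma \ref{transform}, Cauchy--Schwarz and \eqref{Ph} yield
\[
1\ll\cS(\nu)\int_\fa|h^\vee|\delta^{-1/2}dx\lesssim\cS(\nu)\,T^{-c(n)}(R_+\rho_+)^{m_+/2}(R_-\rho_-)^{m_-/2}.
\]
Thus $\cS(\nu)\gtrsim T^{c(n)+m_+/6}$ in case (a), and $\cS(\nu)\gtrsim T^{c(n)+m_-/4}$ in case (b). We conclude by \eqref{red}.\qed

\section{Cusp forms near a given ray}

From now on $\Gamma=\GL_n(\Z)$, and $f$ runs over an orthonormal basis of Hecke--Maass cusp forms. Let $G=\PGL_n(\R)=UAK$, with Iwasawa projection $H$. We represent elements of $G$ by matrices of determinant $\pm1$.

Fix $0\ne\xi\in\fa$, and let $d$ be the number of pairs $j<l$ with $\xi_j\ne\xi_l$. Fix a Paley--Wiener function $h_0\ne0$ which is non-negative on $\fa$, and put $h_T(\nu)=\sum_wh_0(w\nu-T\xi)$. This is real on unitary parameters.

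Let $P$ be a power of $h_T$ times a fixed symmetric trigonometric polynomial. By the spherical Paley--Wiener theorem, $h_TP$ is the transform of a bi-$K$-invariant function supported in a fixed compact set. By spherical inversion this function has the form
\begin{equation}\label{kernel}
T^d\int_Ke^{-2iT\xi\cdot H(\kappa x)}\,b(x,\kappa)\,d\kappa .
\end{equation}
Here and below $b$ denotes a smooth function with support and derivatives bounded independently of $T$. Indeed, one unfolds the sum over $w$ and notes that the Plancherel density at $T\xi+\zeta$ is $\ll T^d(1+|\zeta|)^{n^2}$.

\begin{lem}\label{exist}
For large $T$ we have $\sum_fh_T(\nu_f)^4\gg T^d$. This remains true when the sum is restricted to $|\nu_f-T\xi|\le T^\eps$, for a suitable ordering of $\nu_f$.
\end{lem}

\begin{proof}
We use the device of Lindenstrauss and Venkatesh \cite{LV}. With $\alpha$ the Satake parameter at $2$, let
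\[
\aleph(\nu,\alpha)=\prod_{S,S'}\Big(\prod_{j\in S}\alpha_j-\prod_{j\in S'}2^{2i\nu_j}\Big),
\]
where $S,S'$ run over the non-empty proper subsets. The non-cuspidal spectrum is built from everywhere unramified cuspidal data on proper Levi subgroups. Each factor of such a datum has central character $|\cdot|^s$. Hence $\aleph$ vanishes on the non-cuspidal spectrum.

Apply the pre-trace formula for $\PGL_n(\Z[\frac12])$ with the multiplier $h_T^4|\aleph|^2$. The identity contributes the Plancherel integral of the multiplier. This is $\gg T^d$, because for real $\nu$ the functions $\aleph(\nu,\cdot)$ form a compact family of non-zero polynomials.

On a bounded subset of $S_n$, finitely many other elements contribute. Choose a small closed ball containing none of their fixed points. On it their contributions are sums of integrals \eqref{kernel} with $x\notin K$. The phase is then a non-constant analytic function, so they are $o(T^d)$. Integrate over the ball and use that $\aleph$ is bounded on the unitary dual.

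The last assertion follows from the decay of $h_0$ and the polynomial growth of the cuspidal spectrum.
\end{proof}

\section{Proof of Theorem \ref{sharp}}

Take $\xi$ to be the projection to $\fa$ of $(0,\dots,0,-\frac12)$, so that $d=n-1$. Put $w_f=h_T(\nu_f)^2$ and $Z=T^\eps$, with $\eps$ small. We now write $A\lesssim B$ for $A\ll Z^{O_n(1)}B$, and call $O_N(T^{-N})$ \emph{negligible}. Since $4\gamma(n)=\lfloor n^2/4\rfloor+\frac13-(n-1)$, Lemma \ref{exist} reduces the theorem to the following estimate.

\begin{prop}\label{avg}
For $n\ge n_0$ we have $\sum_fw_f^2\|f\|_\infty^2\lesssim T^{\lfloor n^2/4\rfloor+1/3}$, with an extra factor $T^{1/2}$ if $n$ is odd.
\end{prop}

A Siegel set is covered by sets $a\cH K$. Here $\cH$ is a fixed compact subset of $UA$, and $a=\operatorname{diag}(a_j)$ has $y_j:=a_j/a_{j+1}\in\{1,2,4,\dots\}$. We allow $\cH$ to be enlarged finitely often. Fix $a$ and put $\delta(a)=\prod_{i<j}a_i/a_j$. For a family of functions $F_f$ indexed by $f$, put
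\[
\cN(F_f)=\sum_fw_f^2\sup_{a\cH}|F_f|^2.
\]

\subsection{Fourier coefficients}
Let $N_k\subset U$ have its off-diagonal entries in the positions $i\le k<j$. Let $V$ be $\{1\}$, $N_k$ or $N_{k'}N_k$ with $k'<k$. It cuts the indices into one, two or three blocks. Let $\delta_V$ be the product of the $a_i/a_j$ over the positions of $V$.

A character of $V(\Z)\backslash V$ has the form $\chi(u)=e^{-2\pi i\sum\chi_{ij}u_{ij}}$, where the integer matrix $(\chi_{ij})$ is supported on the blocks adjacent to the diagonal. Let $f_\chi$ be the corresponding Fourier component of $f$, and $f_\cX=\sum_{\chi\in\cX}f_\chi$.

Call $\gamma\in U(\Z)$ \emph{short} if $a^{-1}\gamma a$ is bounded. For $i<j$ in the same block, conjugation by $1+sE_{ij}$ adds $s$ times row $i$ of $\chi$ to row $j$, and subtracts $s$ times column $j$ from column $i$. This element is short when $|s|\le a_i/a_j$.

Let $\cK_1,\cK_2$ be the kernels with transforms $h_T,h_T^2$. For $g\in a\cH$ put
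\[
J_\chi(g)=\delta_V^{-1}\int_V\cK_2(g^{-1}ug)\chi(u)\,du.
\]

\begin{lem}\label{abstract}
We have $J_\chi\ge0$. Suppose that, on an enlarged $\cH$, the function $\eta\mapsto\sum_{\chi\in\cX}J_\chi(a\eta)$ has supremum at most $D_\infty$ and integral at most $D_1$. Suppose also that each $\chi\in\cX$ has at least $\Omega$ distinct conjugates under short elements. Then
\[
\cN(f_\cX)\ll\delta(a)D_\infty D_1/\Omega.
\]
\end{lem}

\begin{proof}
Let $\Phi(x)=\int_V\chi(u)\cK_1(g^{-1}ux)\,du$. Then
\[
h_T(\nu_f)f_\chi(g)=\int_{V\backslash G}f_\chi\Phi=\int_{V(\Z)\backslash G}f\Phi,\qquad
\int_{V\backslash G}|\Phi|^2=\delta_VJ_\chi(g).
\]
Each coset in the support of $\Phi$ meets an enlarged $a\cH K$ in a set of $V$-measure $\gg\delta_V$. By Cauchy--Schwarz, $w_f|f_\chi(g)|^2\ll J_\chi(g)\int_{a\cH}|f_\chi|^2$. Therefore
\begin{equation}\label{sob}
w_f|f_\cX(g)|^2\ll D_\infty\sum_{\chi\in\cX}\int_{a\cH}|f_\chi|^2.
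\end{equation}

The function $\Psi=\sum_{\gamma\in V(\Z)\backslash U(\Z)}\Phi(\gamma\,\cdot)$ on $U(\Z)\backslash G$ is supported in a Siegel set, and this set maps to $\Gamma\backslash G$ with bounded multiplicity. So Bessel's inequality gives $\sum_fw_f|f_\chi(g)|^2\ll\|\Psi\|_2^2$.

When $\|\Psi\|_2^2$ is unfolded, a class $\gamma$ contributes only if it has a short representative and fixes $\chi$. It then contributes at most $\|\Phi\|_2^2$. There are $O(\delta(a)/\delta_V)$ short classes, and products of two short elements are short. So $O(\delta(a)/(\delta_V\Omega))$ of them fix $\chi$. Hence $\sum_fw_f|f_\chi(g)|^2\ll\delta(a)J_\chi(g)/\Omega$. Combine this with \eqref{sob}.
\end{proof}

\subsection{Localization near rank one}\label{loc}
Since $\cK_2$ is invariant under transposition, \eqref{kernel} can be written as $T^{n-1}\int_{\R^n}(|xv|/|v|)^{iT}b(x,v)\,dv$, with $|v|\asymp1$ on the support. Let $\beta_0$ be a bump function at $1$. By homogeneity and stationary phase,
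\[
\int_{\R^n}e^{iT(z\cdot v-\log|z|)}\beta_0(|z||v|)\,|v|^n\,dz=c_T|v|^{iT},\qquad|c_T|\asymp T^{-n/2}.
\]
Apply this identity to $xv$, integrate over $V$, and change variables. We obtain
\begin{equation}\label{J}
J_\chi(a\eta)=T^{\frac{3n}2-1}\iint e^{iT(z\cdot v-\log|z^\circ|-\log|v^\circ|)}\,
\beta\Big(\big(Tz_iv_j-2\pi\chi_{ij}\tfrac{a_i}{a_j}\big)_{ij};z,v\Big)dz\,dv.
\end{equation}
Here $z^\circ={}^t\eta z$ and $v^\circ=\eta^{-1}v$, and $(i,j)$ runs over the positions of $V$. The function $\beta$ is Schwartz in its first argument, smooth, and supported on $|z|,|v|\asymp1$, all uniformly in $T$ and $\eta$.

Up to a negligible error, summable over $\chi$, only the points with
\begin{equation}\label{star}
|Tz_iv_j-2\pi\chi_{ij}a_i/a_j|\le Z\qquad\text{for all positions of }V
\end{equation}
matter. A given point satisfies \eqref{star} for $\lesssim1$ characters. Write $z_{(r)},v_{(r)}$ for the components in the $r$th block.

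\begin{lem}\label{Jbound}
In the following two situations one may take $D_\infty\lesssim T^{1/3}D$ and $D_1\lesssim D$, up to negligible errors.
\begin{enumerate}
\item[(a)] There are two blocks, and $D=T^{n-1}\vol\cZ$. Here $\cZ$ is the set of bounded $(z_{(1)},v_{(2)})$ satisfying \eqref{star} for some $\chi\in\cX$.
\item[(b)] There are three blocks, each $\chi\in\cX$ has in both of its blocks an entry $\chi_{ij}\ne0$ with $a_i/a_j\ge Z^3$, and $D=T^{3n/2-1}\sup_\eta\vol\cZ$. Here $\cZ$ is the set of $(z,v)$ with $|z|,|v|\asymp1$ satisfying \eqref{star} for some $\chi\in\cX$, and also
\begin{equation}\label{star2}
z^\circ=v^\circ/|v^\circ|^2+O(ZT^{-1/2}).
\end{equation}
On $\cZ$ we have $z_{(1)},v_{(3)}=o(1)$ and $z\cdot v=1+o(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) In the variables $z^\circ,v^\circ$, the amplitude has bounded derivatives in $v^\circ_{(1)}$ and $z^\circ_{(2)}$, and we may separate these two by a Fourier series. The Hessian of $\log|v^\circ|$ in $v_{(1)}^\circ$ degenerates only where $|v_{(1)}^\circ|=|v_{(2)}^\circ|$. There its kernel is the radial line, along which the third derivative is non-zero.

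The only degenerate critical points are therefore folds, with caustic $\kappa:=2|z_{(1)}^\circ||v_{(2)}^\circ|=1$, and the linear term $z_{(1)}^\circ\cdot v_{(1)}^\circ$ unfolds them. By \cite[Theorem 7.7.19]{Ho}, the $v^\circ_{(1)}$-integral is $\ll T^{-k/2}(T^{-2/3}+|1-\kappa|)^{-1/4}$. The same bound, with $n-k$ in place of $k$, holds for $z^\circ_{(2)}$. Hence
\[
\sum_{\chi\in\cX}J_\chi(a\eta)\lesssim T^{n-1}\int_\cZ(T^{-2/3}+|1-\kappa|)^{-1/2}.
\]
The set $\cZ$ does not depend on $\eta$, and scaling one block of $\eta$ scales $\kappa$. Both bounds follow.

(b) By \eqref{star} we may assume that $T|z_{(1)}|,\,T|v_{(3)}|\gg Z^3$ and $T|z_{(1)}||v_{(3)}|\ll Z$. So both vectors are $O(Z^{-2})$, and one of them is $O((Z/T)^{1/2})$. By symmetry let this be $z_{(1)}$.

Each derivative of the amplitude in $v_{(1)},v_{(2)},z_{(3)}$ then costs $O((ZT)^{1/2})$. Integration by parts restricts us to the set where the corresponding derivatives of the phase are $O(ZT^{-1/2})$. To this accuracy,
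\[
z^\circ_{(r)}=v^\circ_{(r)}/|v^\circ|^2\quad(r=1,2),\qquad v^\circ_{(3)}=z^\circ_{(3)}/|z^\circ|^2.
\]
Put $\varrho=|z^\circ|^2|v^\circ|^2$ and $\alpha=|v_{(3)}^\circ|^2/|v^\circ|^2=o(1)$. Taking norms gives $(\varrho-1)(1-\alpha(\varrho+1))\ll ZT^{-1/2}$, and \eqref{star2} follows. Now take absolute values in \eqref{J}.
\end{proof}

Characters which contribute no point to $\cZ$, for any $\eta$, give a negligible contribution to $\cN$. We discard them without comment.

\subsection{Decomposition of $f$}
Suppose that the largest $y_k$ exceeds $T^2$, and take $V=N_k$. Only $\chi\ne0$ occur, by cuspidality. Then \eqref{J} and Lemma \ref{abstract} give $\cN(f)\ll_Ny_k^{-N}$. This leaves $\lesssim1$ values of $a$.

Put $Y=Ta_n/a_1$. Then
\begin{equation}\label{delta}
\delta(a)=(T/Y)^{\lfloor n^2/4\rfloor}\prod_{j\le n/2}(a_1/a_j)^{-(n+1-2j)}\prod_{j>n/2}(a_j/a_n)^{-(2j-n-1)}.
\end{equation}
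Lemma \ref{abstract} with $V=\{1\}$ gives $\cN(f)\ll\delta(a)T^{2n-2}$. For large $n$ this is enough when $Y\ge T^{1/10}$.

So let $Y<T^{1/10}$. Let $p\le q$ be the first and last indices with $y_j\ge Z^3$. Thus $a_1/a_p\lesssim1$ and $a_{q+1}/a_n\lesssim1$. Let $k$ be the last index with $a_k^2\ge a_1a_n$, except that we replace $k$ by $k+1$ if $k=n/2$ and $y_k\le Z^{4n}Y$. Since $a_1/a_n>T^{9/10}$, we have $p\le k\le q$. Put
\[
\theta_j=\begin{cases}a_1/a_j,&j\le k,\\ a_j/a_n,&j>k,\end{cases}\qquad
\Theta=\prod_j\theta_j,\qquad\Theta'=\prod_{|n+1-2j|\ge2}\theta_j.
\]

We shall see that $\cN(f)$ is negligible unless $Y\gtrsim1$. Write $A\preccurlyeq B$ for $A\lesssim Y^{O(n)}B$, where the constant in $O(n)$ is \emph{absolute}. We have $\theta_j=\min(a_1/a_j,a_j/a_n)$, except for a factor $\lesssim Y^2$ at one index. So \eqref{delta} gives
\[
\delta(a)\Theta\Theta'\preccurlyeq(T/Y)^{\lfloor n^2/4\rfloor},
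\]
with an extra factor $\theta_{(n+1)/2}\lesssim T^{1/2}$ if $n$ is odd. For $n\ge n_0$ the factor $Y^{-\lfloor n^2/4\rfloor}$ absorbs $Y^{O(n)}$. By Lemmas \ref{abstract} and \ref{Jbound}, it now suffices to split $f$ into boundedly many pieces $f_\cX$ for which
\begin{equation}\label{goal}
D^2/\Omega\preccurlyeq\Theta\Theta'.
\end{equation}

For $i\le j$ let $P_{i,j}$ be the average, on the left, over $N_i\cap N_j$ modulo its integer points. These subgroups are normal in $U$. So the $P_{i,j}$ are commuting projections which do not increase sup norms on $U(\Z)\backslash U$. Cuspidality says that $P_{j,j}f=0$.

\begin{lem}\label{negl}
For $p\le j\le q$, the quantity $\cN(P_{p,j}P_{j,q}f)$ is negligible.
\end{lem}

\begin{proof}
The function vanishes if $j=p$ or $j=q$. Otherwise it is a sum of components $f_\chi$ for $V=N_pN_q$. Both blocks of $\chi$ are non-zero, by cuspidality. The first vanishes in the columns $>j$, and the second in the rows $\le j$. As $T|z_{(1)}|,\,T|v_{(3)}|\gg Z^3$, condition \eqref{star} forces $v_l=o(1)$ for $l>j$ and $z_i=o(1)$ for $i\le j$. Then $z\cdot v=o(1)$, so the set $\cZ$ of Lemma \ref{Jbound}(b) is empty.
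\end{proof}

Up to a negligible term, $f$ is therefore
\begin{equation}\label{three}
(1-P_{p,k})(1-P_{k,q})f+P_{p,k}(1-P_{k,q})f+(1-P_{p,k})P_{k,q}f.
\end{equation}
The last two terms are exchanged by the symmetry which swaps $z$ and $v$, inverts $a$ and reverses the indices. This symmetry preserves the form of \eqref{star}, \eqref{star2} and \eqref{goal}. So we treat the first two.

\subsection{The first term}
Here $V=N_k$, and $\chi_{i_0j_1},\chi_{i_1j_0}\ne0$ for some $i_0\le p$ and $j_0>q$. If $\chi_{i_0j_0}\ne0$ we take $i_1=i_0$ and $j_1=j_0$. We split $\cX$ according to the four indices.

On $\cZ$ we have $T|z_{i_0}v_{j_1}|\gtrsim a_1/a_{j_1}$ and $T|z_{i_1}v_{j_0}|\gtrsim a_{i_1}/a_n$. If $\chi_{i_0j_0}=0$, we also have $T|z_{i_0}v_{j_0}|\le Z$, and hence
\begin{equation}\label{corner}
|z_{i_0}|\lesssim a_n/a_{i_1},\qquad|z_{i_1}v_{j_1}|\gg Z^{-3n-1}y_k/Y.
\end{equation}
By the choice of $k$, this case can occur only if $k\ne n/2$. In both cases $|z_{i_1}|,|v_{j_1}|\gtrsim1/Y$, and so $Y\gtrsim1$.

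\smallskip\noindent\textsc{Volume.} Fix $z_{i_0},z_{i_1}$, and let $j>k$. Put $\varrho=1/(T|z_{i_0}|)\lesssim a_{i_1}/a_1$. Row $i_0$ of \eqref{star} confines $v_j$ to $\lesssim1+a_j/(\varrho a_1)$ intervals of length $\lesssim\varrho$. If $\varrho\le a_j/a_1$, their total length is $\lesssim a_j/a_1$. Otherwise there are $\lesssim1$ intervals, and row $i_1$ cuts each down to measure $\lesssim Y/T+\varrho a_j/a_{i_1}\lesssim a_j/a_1$.

So $v_j$ lies in a set of measure $\lesssim a_j/a_1=Y\theta_j/T$. In the same way, once $v_{(2)}$ is fixed, each remaining $z_i$ lies in a set of measure $\lesssim Y\theta_i/T$. If $i_1\ne i_0$, the first bound in \eqref{corner} supplies the factor for $i_1$. Thus $\vol\cZ\lesssim\prod_{j\ne i_0}(Y\theta_j/T)$, and $D\preccurlyeq\Theta$.

\smallskip\noindent\textsc{Conjugates.} Adding multiples of row $i_0$ to later rows gives $\Omega\gtrsim\prod_{j\le k}\theta_j$. Using column $j_0$ gives $\Omega\gtrsim\prod_{j>k}\theta_j$. If $k\ne n/2$, one of these products is at least $\Theta/\Theta'$. If $k=n/2$, then $\chi_{i_0j_0}\ne0$. The two sets of multipliers can then be read off from column $j_0$ and row $i_0$, so $\Omega\gtrsim\Theta$. This proves \eqref{goal}.

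\subsection{The second term}
We have $P_{p,k}f=\sum_{p<l\le k}(P_{l-1,k}-P_{l,k})f$, and the $l$th summand is fixed by $P_{l-1,q}$. By Lemma \ref{negl} it suffices to consider
\[
(1-P_{p,l-1})(P_{l-1,k}-P_{l,k})(1-P_{k,q})f.
\]
This is a sum $f_\cX$ for $V=N_{l-1}N_k$. The first block of $\chi$ has a non-zero row $i_0\le p$. The second has a non-zero column $j_0>q$, and its row $l$ is non-zero. We split $\cX$ according to $i_0,j_0$ and apply Lemma \ref{Jbound}(b).

At a point of $\cZ$ there is $m\in[l,k]$ with $|z_m|,|v_m|\asymp1$. Since $T|z_{i_0}|,\,T|v_{j_0}|\gg Z^3$, condition \eqref{star} shows that $\chi_{i_0m}$ and $\chi_{mj_0}$ are non-zero. Using also $T|z_{(1)}||v_{(3)}|\ll Z$, we get
\begin{equation}\label{sizes}
T|z_{i_0}|\gtrsim\frac{a_1}{a_m},\qquad T|v_{j_0}|\gtrsim\frac{a_m}{a_n},\qquad
|z_{(1)}|\lesssim\frac{a_n}{a_m},\qquad|v_{(3)}|\lesssim\frac{a_m}{a_1}.
\end{equation}
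In particular $Y\gtrsim1$. Moreover
\begin{equation}\label{close}
a_l/a_m\lesssim Y.
\end{equation}
Indeed, if $\chi_{lj_0}\ne0$, then $a_l/a_n\lesssim T|v_{j_0}|\lesssim Ta_m/a_1$. If $\chi_{lj_0}=0$, then $|z_l|\lesssim a_n/a_m$, and an entry $\chi_{lj}\ne0$ gives $a_l/a_m\le a_l/a_j\lesssim1+T|z_lv_j|\lesssim Y$.

\smallskip\noindent\textsc{Volume.} Fix $m$. We use the coordinates
\[
\alpha_j=z_jv_m\quad(j<l),\qquad\alpha_j=z_j/z_m\quad(l\le j\le k,\ j\ne m),\qquad\alpha_j=z_mv_j\quad(j>k),
\]
together with $z_m$, $v_{(1)},v_{(2)}$ and $z_{(3)}$. The Jacobian is $\asymp1$.

For $j<l$ and for $j>k$, \eqref{star} and \eqref{sizes} confine $\alpha_j$ to $\lesssim Y\theta_j$ intervals of length $2Z/T$. For $l\le j\le k$, the position $(j,j_0)$ in \eqref{star} confines $\alpha_j$, once $\alpha_{j_0}$ is fixed, to a set of measure $\lesssim a_n/a_m+a_n/a_j$. By \eqref{close} this is $\lesssim Y^2\theta_j/T$.

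Now fix $z_m$ and the $\alpha_j$, and write \eqref{star2} as $z=\nabla\log|\eta^{-1}v|+O(ZT^{-1/2})$. Regard the first $k$ equations as conditions on $(v_{(1)},v_{(2)})$. Since $z_{(1)},v_{(3)}=o(1)$, they involve a $C^1$-small perturbation of the gradient of $\log|\eta^{-1}v|$ restricted to $v_{(3)}=0$. That gradient is a diffeomorphism of $\R^k\setminus0$. So these equations leave a set of volume $\lesssim T^{-k/2}$. The other equations confine $z_{(3)}$ to volume $\lesssim T^{-(n-k)/2}$. Altogether $D\preccurlyeq\Theta/\theta_l$.

\smallskip\noindent\textsc{Conjugates.} Perform short operations using row $m$ on the rows $m<j\le k$, column $j_0$ on the columns $k<j<j_0$, and row $i_0$ on the rows $i_0<j<l$. As $\chi_{mj_0}\ne0$, the second block of the result determines the first two sets of multipliers. The first block then determines the third. Hence
\[
\Omega\gtrsim\prod_{j<l}\theta_j\prod_{m<j\le k}\frac{\theta_j}{\theta_m}\prod_{j>k}\theta_j\ge\Theta\,\theta_m^{-(k-l+1)}.
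\]
By \eqref{close} we obtain $D^2/\Omega\preccurlyeq\Theta\,\theta_l^{k-l-1}$. At least $k-l-1$ of the indices $j\in[l,k]$ occur in $\Theta'$, and each has $\theta_j\ge\theta_l\ge1$. This proves \eqref{goal} for the second term of \eqref{three}, and completes the proof of Proposition \ref{avg} and Theorem \ref{sharp}.\qed

\end{document}
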